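\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\O{{\mathcal O}}
\def\G{{\mathcal G}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fg{{\mathfrak g}}
\def\fj{{\mathfrak j}}
\def\fl{{\mathfrak l}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fr{{\mathfrak r}}
\def\fs{{\mathfrak s}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
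\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Cremona dimension of $\Aut(F_n)$]
{The Cremona dimension of the automorphism group of a free group is $3n-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For $n\geq 9$, the least dimension of a complex variety on which $\Aut(F_n)$ acts faithfully
by birational transformations is $3n-2$, and for $\Out(F_n)$ it is $3n-3$. The same values hold
for subgroups of finite index, and they are attained on rational varieties.
\end{abstract}

\maketitle

\section{Introduction and the results}

Let $F_n$ be the free group with basis $x_1,\ldots,x_n$. By a \emph{variety} we mean an integral separated
scheme of finite type over $\C$. We write $\Bir(X)$ for the group of birational transformations of a variety $X$,
and $\Cr_m=\Bir(\PP^m)$ for the Cremona group of rank $m$. The \emph{Cremona dimension} of a group is the
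least $m$ such that the group embeds in $\Cr_m$.

The group $\Aut(F_n)$ acts on $\Hom(F_n,\SL_2(\C))$ by precomposition. Dividing by conjugation gives the
character variety, which has dimension $3n-3$ and carries an action of $\Out(F_n)$. If one records a point of $\PP^1$ before
dividing, one gets a variety of dimension $3n-2$ on which inner automorphisms act nontrivially.
Our results say that there are no smaller faithful actions.

\begin{Theorem}\label{thm:aut}
Let $n\geq 9$ and let $\Gamma$ be a subgroup of finite index in $\Aut(F_n)$. If $\Gamma$ embeds in $\Bir(X)$
for a variety $X$, then $\dim X\geq 3n-2$. Conversely, $\Aut(F_n)$ embeds in $\Cr_{3n-2}$.
\end{Theorem}

\begin{Theorem}\label{thm:out}
Let $n\geq 9$ and let $\Gamma$ be a subgroup of finite index in $\Out(F_n)$. If $\Gamma$ embeds in $\Bir(X)$
for a variety $X$, then $\dim X\geq 3n-3$. Conversely, $\Out(F_n)$ embeds in $\Cr_{3n-3}$.
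\end{Theorem}

Formanek and Procesi~\cite{fp} showed that $\Aut(F_n)$ is not linear for $n\geq 3$, and that $\Out(F_n)$ is not
linear for $n\geq 4$. The dimension of a faithful action on a variety is a natural substitute for the dimension
of a faithful representation. The problem of finding its least value for $\Aut(F_n)$, and of finding the Cremona dimension,
was taken up by Popov. He obtained the upper bound $3n$ in~\cite{p1} and then lowered it by one:

\begin{Theorem}\cite{p2}
If $n\geq 3$, then $\Aut(F_n)$ embeds in $\Cr_{3n-1}$.
\end{Theorem}

The lower bounds known to us come from the $p$--adic method of Cantat and Xie~\cite{cx}.
They proved that a subgroup of finite index in $\SL_n(\Z)$, $n\geq3$, needs dimension $n-1$ to act faithfully, and they gave a linear
lower bound for regular actions of mapping class groups. The largest direct products of nonabelian free groups in $\Out(F_n)$ have
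$2n-4$ factors~\cite{hw}, and the method applied to these gives bounds of size about $2n$.
Such a product alone cannot give more, since it acts faithfully on $(\PP^1)^{2n-4}$. As far as we know,
even the coefficient of $n$ in the true value was undetermined.

We record two consequences.

\begin{Corollary}
Let $n\geq 9$. Then $\Cr_m$ contains $\Aut(F_n)$ if and only if $m\geq 3n-2$, and it contains $\Out(F_n)$
if and only if $m\geq 3n-3$.
\end{Corollary}

\begin{Corollary}
Let $n\geq 9$. The least dimension of a variety whose group of regular automorphisms contains $\Aut(F_n)$ is $3n-2$.
For $\Out(F_n)$ it is $3n-3$.
\end{Corollary}

The first follows from the theorems because $\Cr_m$ embeds in $\Cr_{m+1}$. For the second, one also uses
Theorems~\ref{thm:T} and~\ref{thm:reg} below. We do not determine the exact values for $n\leq 8$; see
Remark~\ref{rem:small}.

The use of commuting subgroups to bound the dimension follows Korkmaz's work~\cite{k} on linear representations of mapping class groups,
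which builds on Franks--Handel~\cite{fh} and has been continued in~\cite{kszz,b}. There, a subgroup commuting with a
Dehn twist preserves the eigenspaces of the twist. This produces an invariant flag, and if the steps of the flag are too small, then a
term of the derived series of a nonsolvable subgroup acts trivially. We replace eigenspaces by tangent spaces to the
orbits of commuting free subgroups of $\Aut(F_n)$. These spaces are supplied by the method of Cantat and Xie.
To get the coefficient $3$ we use the feature of $\Aut(F_n)$ on which~\cite{fp} rests: each of these free subgroups
is also a diagonal subgroup in a product of its conjugates.

The paper is arranged as follows. Section~\ref{sec:lie} contains four lemmas on Lie algebras.
Section~\ref{sec:background} collects what we need about birational actions and about $\Aut(F_n)$.
In Section~\ref{sec:orbits} we study commuting Lie algebras of vector fields; the main step is
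Lemma~\ref{lem:main}. The lower bounds are proved in Section~\ref{sec:lower}, in a form that
locates part of the kernel of any smaller action. The faithful actions are constructed in Section~\ref{sec:faithful}.

\section{Preliminaries on Lie algebras}\label{sec:lie}

In this section $K$ is a field of characteristic zero. Lie algebras may have infinite dimension unless we say
otherwise. We write $\fg'=[\fg,\fg]$, and we denote the Killing form of a finite-dimensional Lie algebra by $\kappa$.

\begin{lemma}\label{lem:codim1}
A Lie algebra with an abelian subalgebra $R$ of codimension at most one is solvable.
\end{lemma}
\begin{proof}
This is clear if $R$ is an ideal. Otherwise there are $x\notin R$ and $r_0\in R$ with $[r_0,x]\in x+R$.
If $r\in R$ and $[r,x]\in cx+R$, then
\[ [r,x]=[r,[r_0,x]]=[r_0,[r,x]]=c\,[r_0,x]. \]
So the derived algebra has dimension one.
\end{proof}

\begin{lemma}\label{lem:commuting}
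Let $\fs\neq0$ be a finite-dimensional semisimple Lie algebra, and let $P,Q$ be subspaces with $[P,Q]=0$.
Then $\codim P+\codim Q\geq 3$, and equality is possible only if $\dim\fs=3$.
\end{lemma}
\begin{proof}
If $P$ or $Q$ is zero, then the sum is at least $\dim\fs\geq 3$. Otherwise each of them lies in the centralizer of
a nonzero element $q$. The codimension of this centralizer is the rank of the nonzero alternating form
$\kappa(q,[\cdot,\cdot])$, which is at least $2$. So the sum is at least $4$.
\end{proof}

\begin{definition}
Let $\delta$ be a derivation of $K$. A \emph{$\delta$--derivation} of a Lie algebra $\fg$ over $K$ is an additive
map $\nabla:\fg\to\fg$ with
\[ \nabla(cu)=\delta(c)u+c\nabla u,\qquad \nabla[u,v]=[\nabla u,v]+[u,\nabla v] \]
for $c\in K$ and $u,v\in\fg$.
\end{definition}

\begin{lemma}\label{lem:killing}
A $\delta$--derivation $\nabla$ of a finite-dimensional Lie algebra $\fg$ preserves the solvable radical, and
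$\delta(\kappa(u,v))=\kappa(\nabla u,v)+\kappa(u,\nabla v)$.
\end{lemma}
\begin{proof}
In a basis, $\nabla$ is the sum of a matrix and the coordinatewise action of $\delta$. Hence
$\delta(\tr L)=\tr[\nabla,L]$ for every linear operator $L$. Since $[\nabla,\ad u]=\ad \nabla u$, this gives the formula.
The radical is the orthogonal complement of $\fg'$, and $\nabla$ preserves $\fg'$.
\end{proof}

A $\delta$--derivation acts on linear forms by $(\nabla\omega)(u)=\delta(\omega(u))-\omega(\nabla u)$, and likewise on
alternating forms. It obeys the Leibniz rule for the wedge product. It also commutes with the
Chevalley--Eilenberg differential $d$, which is $K$--linear and is given on linear forms by
$d\theta(u,v)=-\theta([u,v])$.

\begin{lemma}\label{lem:forms}
Let $\nabla$ be a $\delta$--derivation of $\fg$. Let $\omega$ be a linear form whose kernel $P$ is a subalgebra,
and suppose that $\omega$ and $\nabla\omega$ are linearly independent on $\fg'$. Then every $\nabla$--invariant
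subalgebra $\fm$ containing $[P,P]$ contains $\fg'$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the plane spanned by $\omega$ and $\nabla\omega$. By hypothesis $d$ is injective on $\Pi$.
Let $\fm^\perp$ be the annihilator of $\fm$; it is $\nabla$--invariant. We must show that $d$ vanishes on $\fm^\perp$.

Let $\theta\in\fm^\perp$. Then $d\theta$ vanishes on $P\times P$, so $\omega\wedge d\theta=0$. For the same reason
$\omega\wedge d\nabla\theta=0$. Applying $\nabla$ to the first equation therefore gives $\nabla\omega\wedge d\theta=0$.
It follows that $d\theta$ lies in the line $\Lambda^2\Pi$.

Suppose that $d\theta\neq0$ for some $\theta\in\fm^\perp$. Since $\fm$ is a subalgebra, $d\theta$ vanishes on
$\fm\times\fm$. So $\omega$ and $\nabla\omega$ are dependent on $\fm$, and there is a nonzero
$\eta\in\Pi\cap\fm^\perp$.

If $\eta$ is a multiple of $\omega$, then $\Pi\subset\fm^\perp$, and $d$ maps $\Pi$ into $\Lambda^2\Pi$.
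If it is not, then $d\eta=c\,\omega\wedge\eta$ with $c\neq0$, and $0=dd\eta=c\,d\omega\wedge\eta$. We also have
$d\omega\wedge\omega=0$, because $P$ is a subalgebra. Hence $d\omega\in\Lambda^2\Pi$, and again $d$ maps $\Pi$
into $\Lambda^2\Pi$. In both cases this contradicts the injectivity of $d$ on $\Pi$.
\end{proof}

\section{The results on birational actions and on $\Aut(F_n)$}\label{sec:background}

We use two published theorems to pass from birational actions to regular ones.

\begin{theorem}\label{thm:T} $($\cite{kno,kkn}$)$
If $n\geq5$, then $\Aut(F_n)$ has Kazhdan's property {\rm (T)}. Hence so do its subgroups of finite index and their
quotients.
\end{theorem}

\begin{theorem}\label{thm:reg} $($\cite{cor,lu}$)$
If a subgroup of $\Bir(X)$ has property {\rm (T)}, then it acts by regular automorphisms on some variety birational to $X$.
\end{theorem}

In the cited papers the second theorem is proved under the weaker hypothesis FW.

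\subsection{Actions on a polydisk}
The material of this subsection is the $p$--adic method of~\cite{cx}, which has its origins in~\cite{bl,bell,poonen}.
We include proofs of the statements in the form in which we use them.

Let $p$ be an odd prime. Let $\O=\Q_p\langle z_1,\ldots,z_m\rangle$ be the algebra of power series whose coefficients
tend to zero, with the Gauss norm. From now on $K$ is the fraction field of $\O$, and
\[ T_\O=\bigoplus_{i=1}^m \O\,\frac{\partial}{\partial z_i}\ \subset\ T=\bigoplus_{i=1}^m K\,\frac{\partial}{\partial z_i}. \]
Thus $T_\O$ is the space of continuous derivations of $\O$. The space $T$ has dimension $m$ over $K$ and is a Lie algebra over $\Q_p$.
Let $\G$ be the group of continuous $\Q_p$--algebra automorphisms $g$ of $\O$ with $\|g-1\|\leq 1/p$.

\begin{proposition}\label{prop:disk}
Let $n\geq5$, let $\Gamma$ have finite index in $\Aut(F_n)$, and let $\phi:\Gamma\to\Bir(X)$ be a homomorphism with $\dim X=m$.
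There are an odd prime $p$, a subgroup $\Gamma_0\subset\Gamma$ which is normal of finite index in $\Aut(F_n)$, and a homomorphism
$\alpha:\Gamma_0\to\G$ with $\ker\alpha=\Gamma_0\cap\ker\phi$.
\end{proposition}
\begin{proof}
By the two theorems we may assume that the action is regular. Passing to the smooth locus, we may also assume that $X$ is smooth.
The group $\Gamma$ is finitely presented. So $X$, the action and a chosen point $y$ come from a smooth scheme $\mathcal X$ of finite type over a
finitely generated subring of $\C$. This ring embeds in $\Z_p$ for some odd prime $p$~\cite{cas}, and we extend scalars to $\Z_p$.

Choose $\Gamma_0$ acting trivially on the finite set $\mathcal X(\Z/p^2)$. The completed local ring of $\mathcal X$ at the
reduction of $y$ is $\Z_p[[u_1,\ldots,u_m]]$. An element of $\Gamma_0$ acts on it by a substitution $u\mapsto F(u)$ with
$F(pa)\equiv pa \pmod{p^2}$ for all $a\in\Z_p^m$. Hence $F(0)\equiv0\pmod{p^2}$, and the linear part of $F$ is the identity modulo $p$.
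The series $p^{-1}F(pz)$ therefore has coefficients in $\Z_p$ tending to zero, and it is congruent to $z$ modulo $p$.
So the action of $\Gamma_0$ on functions, written in the coordinates $z=u/p$, gives a homomorphism $\alpha$ to $\G$.

The local ring embeds in $\O$, and its fraction field is the function field of the geometrically irreducible generic fiber of $\mathcal X$.
Hence $\alpha(\gamma)=1$ if and only if $\phi(\gamma)=1$.
\end{proof}

On operators of norm at most $1/p$, the exponential, logarithm and Baker--Campbell--Hausdorff series converge and satisfy the usual
identities~\cite[Ch.~II, \S8]{bou}. For $g\in\G$, the operator $\log g=\lim_j (g^{p^j}-1)/p^j$ is a derivation, so it lies in $T_\O$.
For a subgroup $H$ of a power $\G^q$, let $\fl(H)\subset T_\O^q$ be the closure of the $\Q_p$--span of $\log H$.

\begin{lemma}\label{lem:dictionary}
Let $H$ be a subgroup of $\G^q$.
\begin{enumerate}
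\item[(i)] If $g\in\G^q$ normalizes $H$, then $[\log g,\fl(H)]\subset\fl(H)$. In particular, $\fl(H)$ is a Lie algebra.
\item[(ii)] If $\fj$ is a closed ideal of $\fl(H)$, then $\{h\in H:\log h\in\fj\}$ is a normal subgroup of $H$.
\item[(iii)] If $\fl(H)$ is solvable, then $H$ is solvable.
\item[(iv)] Every $K$--subspace of $T^q$ meets $T_\O^q$ in a closed set. In particular, $\fl(H)$ and $\log H$ have the same $K$--span.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), note that $[\log g,Z]=\lim_j (g^{p^j}Zg^{-p^j}-Z)/p^j$. Part (ii) follows from the Baker--Campbell--Hausdorff formula and the identity
$\log(ghg^{-1})=\exp(\ad\log g)\log h$. These two formulas also show that $\fl([H,H])$ lies in the closure of $\fl(H)'$, and (iii) follows by induction.
For (iv), a $K$--subspace is cut out by linear equations with coefficients in $\O$.
\end{proof}

\subsection{Commuting free subgroups}
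Let $n\geq5$ and let $A=\langle x_1,x_2,x_3\rangle\subset F_n$. For $j\geq4$ and $w\in A$, define automorphisms
\[ r_j(w):x_j\mapsto x_jw,\qquad l_j(w):x_j\mapsto w^{-1}x_j, \]
each fixing the other basis elements. We call the $2n-6$ maps $r_j,l_j:A\to\Aut(F_n)$ the \emph{ends} of the basis, and we set
\[ M=r_4(A). \]
Let $\iota(w)$ be conjugation by $w$. We regard $\Aut(A)$ as the subgroup of $\Aut(F_n)$ which preserves $A$ and fixes $x_j$ for $j\geq4$.

\begin{lemma}\label{lem:ends}
\begin{enumerate}
\item[(i)] The ends and $\iota$ are injective homomorphisms on $A$, and their images commute with one another.
The image of each end is conjugate to $M$ and meets $\Inn(F_n)$ trivially.
\item[(ii)] If $e$ is an end and $\sigma\in\Aut(A)$, then $\sigma e(w)\sigma^{-1}=e(\sigma(w))$.
\item[(iii)] For each end $e$, there are three distinct ends $e_1,e_2,e_3$ of another basis, again beginning with $x_1,x_2,x_3$, such that
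$e(w)=e_1(w)e_2(w)e_3(w)$ for all $w\in A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) are direct checks. For (iii), after permuting and inverting $x_4,\ldots,x_n$ we may assume that $e=r_4$. Replace
$x_5$ by $y=x_4^{-1}x_5x_4$. Then $e(w)$ sends $x_4$ to $x_4w$ and $y$ to $w^{-1}yw$, and it fixes the other elements of the new basis.
\end{proof}

\section{Orbits and stabilizers of commuting actions}\label{sec:orbits}

An \emph{action} of a Lie algebra $\fa$ over $\Q_p$ is a Lie algebra homomorphism $\xi:\fa\to T$. We call it \emph{solvable} if its
image is solvable. Let $\fa_K=K\otimes_{\Q_p}\fa$, with the $K$--bilinear bracket, and extend $\xi$ to a $K$--linear map $\fa_K\to T$.
We write
\[ D_\xi=\xi(\fa_K),\qquad \fn_\xi=\ker(\xi:\fa_K\to T). \]
One should think of these as the tangent space of the orbit and the stabilizer at the generic point. The action is solvable if and only if
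$\fn_\xi$ contains a term of the derived series of $\fa_K$.

For $\delta\in T$, the rule $\delta\cdot(c\otimes a)=\delta(c)\otimes a$ defines a $\delta$--derivation of $\fa_K$. For $u=\sum c_i\otimes a_i$ we have
\begin{equation}\label{eq:leibniz}
[\delta,\xi(u)]=\xi(\delta\cdot u)+\sum c_i\,[\delta,\xi(a_i)].
\end{equation}

\begin{lemma}\label{lem:stab}
Let $\xi$ be an action.
\begin{enumerate}
\item[(i)] If $u\in\fn_\xi$ and $v\in\fa_K$, then $\xi(v)\cdot u+[v,u]\in\fn_\xi$. In particular, $\fn_\xi$ is a subalgebra.
If it is an ideal, then $\delta\cdot\fn_\xi\subset\fn_\xi$ for all $\delta\in D_\xi$.
\item[(ii)] If $\delta$ commutes with $\xi(\fa)$, then $\delta\cdot\fn_\xi\subset\fn_\xi$ and $[\delta,D_\xi]\subset D_\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in\fa$, part (i) follows from~\eqref{eq:leibniz} with $\delta=\xi(v)$. The expression in (i) is $K$--linear in $v$, so the general case follows.
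Part (ii) is immediate from~\eqref{eq:leibniz}.
\end{proof}

Let $\xi_1,\ldots,\xi_k$ be actions of $\fa_1,\ldots,\fa_k$ whose images commute with one another. Write $D_i$ and $\fn_i$ for $D_{\xi_i}$ and $\fn_{\xi_i}$.
The partial sums of the $D_i$, taken from the left and from the right, form two flags in $D=D_1+\cdots+D_k$. Let
\[ P_i=\xi_i^{-1}\Big(\sum_{j<i}D_j\Big),\qquad Q_i=\xi_i^{-1}\Big(\sum_{j>i}D_j\Big), \]
which are subspaces of $(\fa_i)_K$. Their codimensions are the sizes of the steps of the two flags. We define the \emph{weight} of $\xi_i$ to be
$w_i=\codim P_i+\codim Q_i$. Then
\begin{equation}\label{eq:weights}
2\dim D=w_1+\cdots+w_k.
\end{equation}

\begin{lemma}\label{lem:goursat}
The spaces $P_i$ and $Q_i$ are subalgebras containing $\fn_i$ as an ideal, and $[P_i,Q_i]\subset\fn_i$.
\end{lemma}
\begin{proof}
Together the $\xi_j$ form an action of $\bigoplus\fa_j$. Its kernel $\mathfrak h\subset\bigoplus(\fa_j)_K$ is a subalgebra by
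Lemma~\ref{lem:stab}. The space $P_i$ consists of the $i^{\rm th}$ coordinates of those elements of $\mathfrak h$ that are supported in $\{j\leq i\}$.
The spaces $Q_i$ and $\fn_i$ arise in the same way from the supports $\{j\geq i\}$ and $\{i\}$. The support of a bracket lies in the intersection
of the two supports, and all the assertions follow.
\end{proof}

\begin{definition}
An action $\xi$ of $\fa$ is \emph{thin} if $\fa_K$ has a subalgebra $P$ of codimension at most one with $[P,P]\subset\fn_\xi$.
\end{definition}

The projective action of $\mathfrak{sl}_2$ on a line is thin. If $\xi$ is thin, then so is its composition with any homomorphism $\fb\to\fa$.

\begin{lemma}\label{lem:weight}
Suppose that $\xi_i$ is not solvable. Then $w_i\geq2$. If moreover $\xi_i$ is not thin, then $w_i\geq3$, and equality implies that $\fn_i$ is an ideal and that
the quotient of $(\fa_i)_K/\fn_i$ by its radical has dimension $3$.
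\end{lemma}
\begin{proof}
Suppose first that $\fn_i$ is an ideal. Then $(\fa_i)_K/\fn_i$ is finite-dimensional and not solvable. The images of $P_i$ and $Q_i$ in its
semisimple quotient commute, so Lemma~\ref{lem:commuting} gives all the assertions.

Suppose now that $\fn_i$ is not an ideal. Then $P_i$ and $Q_i$ are proper, so $w_i\geq2$. Assume that $w_i\leq3$, say with $\codim P_i=1$.
Then $P_i$ is the normalizer of $\fn_i$, so it contains $Q_i$, with codimension at most one. Hence $[P_i,P_i]=[P_i,Q_i]\subset\fn_i$, and $\xi_i$ is thin.
\end{proof}

\subsection{The main lemma}
The next lemma is what distinguishes the ends of a basis from the factors of an arbitrary product of free groups.

\begin{lemma}\label{lem:main}
Let $\xi_1,\xi_2,\xi_3$ be commuting actions of the same Lie algebra $\fa$, none of which is solvable. Then the action
$\xi=\xi_1+\xi_2+\xi_3$ is not thin.
\end{lemma}
\begin{proof}
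Suppose that $P=\ker\omega$ is a subalgebra of $\fa_K$ with $[P,P]\subset\fn_\xi$, where $\omega$ is a linear form, possibly zero.
Let $\fb=\fa'$. For $\delta\in T$, write $\delta\cdot\omega$ for the action of the $\delta$--derivation $u\mapsto\delta\cdot u$ on $\omega$.

\smallskip
\textbf{Step 1:} We claim that for each $i$ there is $\delta\in\xi_i(\fb)$ such that $\omega$ and $\delta\cdot\omega$ are independent on $\fb_K$.

Suppose that this fails, say for $i=1$. Then $R=P\cap\fb_K$ is invariant under $u\mapsto\delta\cdot u$ for every $\delta\in\xi_1(\fb)$. The same is then true of
the subspaces
\[ I_0=[R,R],\qquad I_{j+1}=[\fb_K,I_j]. \]
Let $u\in I_0$, $b\in\fb$ and $\delta=\xi_1(b)$. Both $u$ and $\delta\cdot u$ lie in $\fn_\xi$, so~\eqref{eq:leibniz} gives
\[ 0=[\delta,\xi(u)]=\xi(\delta\cdot u)+\xi_1([b,u])=\xi_1([b,u]). \]
Thus $I_1\subset\fn_1$. By Lemma~\ref{lem:stab}(i) and the invariance of $I_j$, the inclusion $I_j\subset\fn_1$ implies $I_{j+1}\subset\fn_1$.
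So $\fn_1$ contains the ideal $I=\sum_{j\geq1}I_j$ of $\fb_K$.

The image of $I_0$ in $\fb_K/I$ is central, and $\fb_K/(I_0+I)$ is solvable by Lemma~\ref{lem:codim1}. Hence $\fb_K/I$ is solvable.
It follows that $\xi_1$ is solvable, contrary to the hypothesis.

\smallskip
\textbf{Step 2:} We claim that $\xi_1(b)+\xi_2(b)\in D_3$ for all $b\in\fb$.

Let $\fm=\{u\in\fa_K:\xi_1(u)+\xi_2(u)\in D_3\}$. This is the space $P_2$ for the ordered pair of commuting actions $(\xi_3,\ \xi_1+\xi_2)$, so it is a
subalgebra by Lemma~\ref{lem:goursat}. It contains $\fn_\xi$, and hence $[P,P]$.

For $\delta\in\xi_3(\fa)$, formula~\eqref{eq:leibniz} shows that $[\delta,D_3]\subset D_3$ and that
$[\delta,(\xi_1+\xi_2)(u)]=(\xi_1+\xi_2)(\delta\cdot u)$. Therefore $\delta\cdot\fm\subset\fm$. Taking $\delta$ as in Step~1, we get
$\fb_K\subset\fm$ from Lemma~\ref{lem:forms}.

\smallskip
\textbf{Step 3:} Let $\fc=[\fa,\fb]$. For $a\in\fa$ and $b\in\fb$, Step~2 and Lemma~\ref{lem:stab}(ii) give
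\[ \xi_1([a,b])=[\xi_1(a),\xi_1(b)+\xi_2(b)]\in D_3. \]
So $\xi_1(\fc)\subset D_3$, and by symmetry $\xi_1(\fc)\subset D_2$. Lemma~\ref{lem:goursat}, applied to the ordering $(\xi_2,\xi_1,\xi_3)$, now gives
$[\fc,\fc]\subset\fn_1$. Since $\fc$ contains $\fa''$, the action $\xi_1$ is solvable. This contradiction proves the lemma.
\end{proof}

\section{The lower bounds}\label{sec:lower}

We prove the following statement. It shows that the kernel of an action in dimension less than $3n-3$ meets a conjugate of
the free group $M=r_4(A)$ nontrivially.

\begin{theorem}\label{thm:lower}
Let $n\geq9$, let $\Gamma$ have finite index in $\Aut(F_n)$, and let $\phi:\Gamma\to\Bir(X)$ be a homomorphism whose kernel meets every conjugate of $M$ in $\Aut(F_n)$
trivially. Then $\dim X\geq3n-3$. If the kernel also meets $\Inn(F_n)$ trivially, then $\dim X\geq3n-2$.
\end{theorem}

\begin{proof}
Set $\varepsilon=1$ if $\ker\phi$ meets $\Inn(F_n)$ trivially, and $\varepsilon=0$ otherwise. Let $m=\dim X$.
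Take $\alpha:\Gamma_0\to\G$ as in Proposition~\ref{prop:disk}, and let $N$ be the index of $\Gamma_0$ in $\Aut(F_n)$. For $\gamma\in\Aut(F_n)$, define
\[ Z_\gamma=N^{-1}\log\alpha(\gamma^N)\in T_\O. \]
Then $\alpha(\gamma^t)=\exp(tZ_\gamma)$ for $t\in N\Z$. To differentiate an identity in $t$ will mean to take difference quotients along $t=Np^j$, $j\to\infty$.

For a subgroup $H\subset\Aut(F_n)$, we abbreviate $\fl(\alpha(H\cap\Gamma_0))$ to $\fl(H)$. This Lie algebra contains $Z_\gamma$ for all $\gamma\in H$,
and its inclusion in $T$ is an action. A subgroup of finite index in a nonabelian free group is not solvable. So the hypothesis and
Lemma~\ref{lem:dictionary}(iii) give:
\begin{equation}\label{eq:nonsolv}
\begin{array}{c}
\text{if $e$ is an end of any basis and $C\subset A$ is a noncyclic subgroup,}\\
\text{then $\fl(e(C))$ is not solvable.}
\end{array}
\end{equation}
Here we consider bases beginning with $x_1,x_2,x_3$. In the same way, $\fl(\iota(A))$ is not solvable if $\varepsilon=1$.

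\medskip
\textbf{Step 1:} We claim that for each end $e$, the action of $\fl(e(A))$ is not thin.

Write $e=e_1e_2e_3$ as in Lemma~\ref{lem:ends}(iii). Let $H\subset\G^3$ consist of the triples $(\alpha e_1(w),\alpha e_2(w),\alpha e_3(w))$, where $w$ runs over the
subgroup of finite index in $A$ on which all three entries are defined. The three projections of $\fl(H)$ to $T$ are commuting actions $\xi_i$. The image of $\xi_i$ is dense
in $\fl(e_i(A))$, so $\xi_i$ is not solvable. Their sum is a homomorphism from $\fl(H)$ to $\fl(e(A))$.
If the action of $\fl(e(A))$ were thin, then this sum would be thin, which Lemma~\ref{lem:main} forbids.

\medskip
\textbf{Step 2:} Consider, in any order, the commuting actions of $\fl(e(A))$ for the $2n-6$ ends $e$ of the standard basis, together with the action of
$\fl(\iota(A))$ if $\varepsilon=1$. Let $D\subset T$ be the $K$--span of all their images. By Step~1 and Lemma~\ref{lem:weight}, every end has weight at least $3$. The
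action coming from $\iota$, if present, has weight at least $2$. So~\eqref{eq:weights} gives
\begin{equation}\label{eq:D}
\dim D\geq 3n-9+\varepsilon.
\end{equation}
If every end has weight at least $4$, then~\eqref{eq:weights} gives
\[ m\geq\dim D\geq4n-12+\varepsilon\geq3n-3+\varepsilon, \]
because $n\geq9$, and we are done.

We may therefore fix an end $e$ of weight $3$. In view of~\eqref{eq:D}, it remains to prove that
\begin{equation}\label{eq:six}
\dim T/D\geq6.
\end{equation}
The six missing directions correspond to the character variety of $A$. We will find functions which are constant along $D$ and play the role of traces.

\medskip
\textbf{Step 3:} Let $\fa=\fl(e(A))$, let $\xi$ be its action, and let $\fn=\fn_\xi$. By Lemma~\ref{lem:weight}, $\fn$ is an ideal. Let $\fr\subset\fa_K$ be the
preimage of the radical of $\fa_K/\fn$. Then $\fs=\fa_K/\fr$ is a simple Lie algebra of dimension $3$. For $u,v\in A$, define
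\[ \lambda(u)=\text{the class of }1\otimes Z_{e(u)}\text{ in }\fs,\qquad f(u,v)=\kappa(\lambda(u),\lambda(v))\in K. \]
We need four properties of these objects.

\smallskip
(a) \emph{If $C\subset A$ is a noncyclic subgroup, then $\lambda(C)$ spans $\fs$. Moreover, $\lambda(u)\neq0$ for $u\neq1$.}

Since $\fn\subset\fr$, the map $\fa_K\to\fs$ factors through $D_\xi\subset T$. By Lemma~\ref{lem:dictionary}(iv), the span of $\lambda(C)$ is
therefore the image of $\fl(e(C))_K$, which is a subalgebra. A proper subalgebra of $\fs$ is solvable, and so is $\fr/\fn$. Hence if the span were proper,
$\fl(e(C))$ would be solvable, contrary to~\eqref{eq:nonsolv}.

The kernel of $\fa\to\fs$ is the ideal $\fa\cap\xi(\fr)$, which is closed by Lemma~\ref{lem:dictionary}(iv). By Lemma~\ref{lem:dictionary}(ii), the elements $u$ of $A_0=e^{-1}(\Gamma_0)$ with $\lambda(u)=0$ form a
normal subgroup of $A_0$. We have just seen that this subgroup must be cyclic, so it is trivial. Since $\lambda(u^N)=N\lambda(u)$, the second assertion follows.

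\smallskip
(b) \emph{If $\delta\in D$, then $\delta f(u,v)=0$ for all $u,v\in A$.}

By the two parts of Lemma~\ref{lem:stab}, the $\delta$--derivation $u\mapsto\delta\cdot u$ of $\fa_K$ preserves $\fn$. By Lemma~\ref{lem:killing} it descends to $\fs$.
There it kills every $\lambda(u)$, so the formula in Lemma~\ref{lem:killing} gives (b).

\smallskip
(c) \emph{For $\sigma\in\Aut(A)$ there is a $Z_\sigma$--derivation $\nabla_\sigma$ of $\fs$ such that $\nabla_\sigma\lambda(u)$ is the class of $[Z_\sigma,Z_{e(u)}]$. It satisfies}
\begin{equation}\label{eq:df}
Z_\sigma f(u,v)=\kappa(\nabla_\sigma\lambda(u),\lambda(v))+\kappa(\lambda(u),\nabla_\sigma\lambda(v)).
\end{equation}

Indeed, $[Z_\sigma,\fa]\subset\fa$ by Lemmas~\ref{lem:ends}(ii) and~\ref{lem:dictionary}(i). The rule
\[ c\otimes a\mapsto Z_\sigma(c)\otimes a+c\otimes[Z_\sigma,a] \]
is a $Z_\sigma$--derivation of $\fa_K$, and it preserves $\fn$ by~\eqref{eq:leibniz}. Now apply Lemma~\ref{lem:killing}.

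\smallskip
(d) \emph{Let $\sigma\in\Aut(A)$ and $u,g\in A$. If $\sigma^t(u)=g^tug^{-t}$ for all $t\in\Z$, then $\nabla_\sigma\lambda(u)=[\lambda(g),\lambda(u)]$.
In particular, $\nabla_\sigma\lambda(u)=0$ if $\sigma$ fixes $u$.}

For $t\in N\Z$, the operators $\alpha(\sigma^t)$ and $\alpha(e(g)^t)$ act in the same way on $Z_{e(u)}$ by conjugation. Differentiating in $t$ gives (d).

\medskip
\textbf{Step 4:} The group $A$ need not act on our polydisk, so $f$ need not be invariant under conjugation. In this step we show that either enough invariance holds or
\eqref{eq:six} is true for a different reason.

Let $B=\langle x_1,x_2\rangle$. For $a\in B$, let $\fs_a\subset\fs\oplus\fs$ be the span of the pairs $(\lambda(w),\lambda(awa^{-1}))$ with $w\in B$.
It is a subalgebra, by Lemma~\ref{lem:dictionary}(i),(iv) applied to the group of pairs $(\alpha e(w),\alpha e(awa^{-1}))$ with $w\in B\cap A_0$. By (a), it projects onto both factors.
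Since $\fs$ is simple, $\fs_a$ is either the graph of an automorphism of $\fs$ or all of $\fs\oplus\fs$.

For $w\in B$, let $\sigma_w\in\Aut(A)$ fix $B$ and send $x_3$ to $wx_3$. Let $b\in B$, $u\in (bx_3)B(bx_3)^{-1}$ and $v\in B$. Then $\sigma_w^t$ fixes $v$
and conjugates $u$ by $(bwb^{-1})^t$. So (c) and (d) give
\[ Z_{\sigma_w}f(u,v)=\kappa\big([\lambda(bwb^{-1}),\lambda(u)],\lambda(v)\big). \]
By (a), the vectors $\lambda(u)$ span $\fs$, and so do the vectors $\lambda(v)$. Using (b), we conclude that for any finite sum with coefficients $c_w\in K$,
\[ \sum_w c_wZ_{\sigma_w}\in D\quad\Longrightarrow\quad\sum_w c_w\lambda(bwb^{-1})=0\ \text{ for all }b\in B. \]
Taking $b=1$ and $b=a$ gives $\dim T/D\geq\dim\fs_a$. So~\eqref{eq:six} holds if some $\fs_a$ equals $\fs\oplus\fs$.

The same argument applies to the other two pairs of generators of $A$. Automorphisms of $\fs$ preserve $\kappa$, so from now on we may assume that
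\begin{equation}\label{eq:conj}
f(aua^{-1},ava^{-1})=f(u,v)\quad\text{for } a,u,v\in\langle x_i,x_j\rangle,\ 1\leq i<j\leq3.
\end{equation}

\medskip
\textbf{Step 5:} Let $\lambda_i=\lambda(x_i)$ and $f_{ij}=f(x_i,x_j)$. The $K$--linear map
\[ \Phi:T\to K^6,\qquad Z\mapsto(Zf_{ij})_{i\leq j}, \]
vanishes on $D$ by (b). We will prove~\eqref{eq:six} by showing that $\Phi$ is onto. We begin with the three coordinates having $i<j$.

For $w\in B$, let $\psi_w\in\Aut(A)$ fix $B$ and send $x_3$ to $wx_3w^{-1}$, and write $\nabla_w=\nabla_{\psi_w}$. By (d), $\nabla_w$ kills $\lambda(B)$, and
$\nabla_w\lambda_3=[\lambda(w),\lambda_3]$.

We first check that $\lambda_1,\lambda_2,\lambda_3$ form a basis of $\fs$. The span of $\lambda_1$ and $\lambda_2$ is invariant under every $\nabla_w$. If it contained
$\lambda_3$, then it would contain all the iterated brackets
\[ [\lambda(w_1),[\lambda(w_2),\ldots,[\lambda(w_k),\lambda_3]\ldots]]=\nabla_{w_k}\cdots\nabla_{w_1}\lambda_3 . \]
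By (a), $\lambda_3$ and these brackets span a nonzero ideal, which is all of $\fs$. This is impossible, since $\dim\fs=3$. By symmetry, no $\lambda_i$ lies in the span of the other two.

By~\eqref{eq:df}, the field $Z_{\psi_w}$ kills $f_{11}$, $f_{22}$, $f_{33}$ and $f_{12}$, while
\[ Z_{\psi_w}f_{i3}=\kappa(\lambda(w),[\lambda_3,\lambda_i])\qquad(i=1,2). \]
The bracket $\Lambda^2\fs\to\fs$ is an isomorphism, so $[\lambda_3,\lambda_1]$ and $[\lambda_3,\lambda_2]$ are independent. The vectors $\lambda(w)$ span $\fs$.
Hence the image of $\Phi$ contains the coordinate vectors for $f_{13}$ and $f_{23}$. By symmetry it also contains the one for $f_{12}$.
In particular, $f_{ij}\neq0$ for $i\neq j$.

\medskip
\textbf{Step 6:} Let $\tau\in\Aut(A)$ send $x_1$ to $x_1x_2$ and fix $x_2$ and $x_3$, and let $Z=Z_\tau$. By (c) and (d), $Z$ kills $f_{22}$ and $f_{33}$. We claim that
$Zf_{11}=2f_{12}$.

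Set $u_i=x_1^ix_2x_1^{-i}$. Then
\[ \tau^t(x_1^N)=(x_1x_2^t)^N=u_1^t\,u_2^t\cdots u_N^t\,x_1^N. \]
Let $g=\alpha e(x_1^N)$ and $L=\log g=NZ_{e(x_1)}$. For $t\in N\Z$, applying $\alpha e$ and Lemma~\ref{lem:ends}(ii) gives
\[ \exp(tZ)\,g\exp(-tZ)=\exp(tZ_{e(u_1)})\cdots\exp(tZ_{e(u_N)})\,g. \]
Differentiating in $t$, we get $Z-gZg^{-1}=\sum_{i=1}^N Z_{e(u_i)}$. On the other hand,
\[ Z-gZg^{-1}=Z-\exp(\ad L)Z=[Z,L]+[L,Y],\qquad Y=\sum_{j\geq2}\frac{(\ad L)^{j-2}[Z,L]}{j!}. \]
Here $Y\in\fa$, because $[Z,L]\in\fa$ and $\fa$ is closed.

Now pass to $\fs$ and pair with $\lambda_1$. The class of $L$ is $N\lambda_1$, so the term $[L,Y]$ contributes nothing. We obtain
\[ N\kappa(\lambda_1,\nabla_\tau\lambda_1)=\sum_{i=1}^N f(x_1,u_i)=Nf_{12}, \]
where the last equality is~\eqref{eq:conj}. The claim follows from~\eqref{eq:df}.

Thus among the three diagonal coordinates of $\Phi(Z)$, only the one for $f_{11}$ is nonzero. By symmetry there are such fields for $f_{22}$ and $f_{33}$.
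Together with Step~5, this shows that $\Phi$ is onto. So~\eqref{eq:six} holds, and
\[ m\geq(3n-9+\varepsilon)+6=3n-3+\varepsilon. \qedhere \]
\end{proof}

\begin{remark}\label{rem:small}
The hypothesis $n\geq9$ was needed only in Step~2, in the case where no end has weight $3$. For $5\leq n\leq8$, one may run Step~1 and the proof of~\eqref{eq:D}
with $\langle x_1,x_2\rangle$ in place of $A$. There are then $2n-4$ ends, and one gets $\dim X\geq3n-6+\varepsilon$. We do not know whether
Theorems~\ref{thm:aut} and~\ref{thm:out} hold for these values of $n$.
\end{remark}

\section{Faithful actions: Proofs of Theorems~\ref{thm:aut} and~\ref{thm:out}}\label{sec:faithful}

The lower bound in Theorem~\ref{thm:aut} is a special case of Theorem~\ref{thm:lower}. For the lower bound in Theorem~\ref{thm:out}, apply Theorem~\ref{thm:lower} to the preimage of
$\Gamma$ in $\Aut(F_n)$. The kernel of the resulting action is $\Inn(F_n)$, which meets every conjugate of $M$ trivially by Lemma~\ref{lem:ends}(i).

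It remains to construct the actions. The one for $\Out(F_n)$ is classical. The one for $\Aut(F_n)$ is a variant of Popov's construction~\cite{p2}, with a Borel subgroup in place of a torus.
We use the following theorem of Horowitz.

\begin{theorem}\label{thm:horowitz} $($\cite{h}$)$
Let $n\geq3$. If an automorphism $\gamma$ of $F_n$ satisfies $\tr\rho(\gamma(w))=\tr\rho(w)$ for all $w\in F_n$ and all homomorphisms $\rho:F_n\to\SL_2(\C)$, then $\gamma$ is inner.
\end{theorem}

Let $V=\Hom(F_n,\SL_2(\C))=\SL_2(\C)^n$, and write $g_i=\rho(x_i)$ for $\rho\in V$. The group $\PGL_2(\C)$ acts on $V$ by conjugation, and diagonally on $V\times\PP^1$.
These actions commute with the action of $\Aut(F_n)$ on $V$. So $\Aut(F_n)$ acts on the fields of invariants
\[ E_1=\C(V)^{\PGL_2(\C)}\ \subset\ E_2=\C(V\times\PP^1)^{\PGL_2(\C)}. \]

\begin{proposition}
Let $n\geq3$. The fields $E_1$ and $E_2$ are purely transcendental over $\C$, of degrees $3n-3$ and $3n-2$. The group $\Out(F_n)$ acts faithfully on $E_1$, and $\Aut(F_n)$ acts
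faithfully on $E_2$.
\end{proposition}
\begin{proof}
A generic pair $(g_1,g_2)$ is determined up to conjugacy by the three independent functions $\tr g_1$, $\tr g_2$ and $\tr g_1g_2$. For such a pair, $1,g_1,g_2,g_1g_2$ is a basis of the
$2\times2$ matrices. The three traces and the coordinates of $g_3,\ldots,g_n$ in this basis are invariant functions which separate generic orbits, so they generate $E_1$.
For each $j\geq3$, the condition $\det g_j=1$ defines a smooth affine quadric of dimension $3$ over the field of the three traces. This quadric has the rational point $g_j=1$, so it is rational.
Hence $E_1$ is purely transcendental of degree $3+3(n-2)$.

For generic $(\rho,z)\in V\times\PP^1$, the points $z$, $g_1z$ and $g_2z$ are distinct, and a unique element of $\PGL_2(\C)$ carries them to $\infty$, $0$ and $1$.
Hence $E_2$ is the function field of
\[ \{g_1:g_1\infty=0\}\times\{g_2:g_2\infty=1\}\times\SL_2(\C)^{n-2}. \]
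The first two factors are cosets of a Borel subgroup. So this variety is rational, of dimension $2+2+3(n-2)$.

Inner automorphisms act trivially on $E_1$, and by Theorem~\ref{thm:horowitz} no other automorphisms do. An element of the kernel of the action on $E_2$ is therefore conjugation by some $w\in F_n$.
Up to the action of $\PGL_2(\C)$, it sends $(\rho,z)$ to $(\rho,\rho(w)z)$. If $w\neq1$, then $\rho(w)$ is not scalar for generic $\rho$, because $F_n$ embeds in $\PGL_2(\C)$.
A generic $\rho$ has trivial stabilizer, so these two pairs lie in different orbits for generic $(\rho,z)$. Hence $w=1$.
\end{proof}

Thus $\Out(F_n)$ embeds in $\Cr_{3n-3}$ and $\Aut(F_n)$ embeds in $\Cr_{3n-2}$. Both theorems are now proved.

\end{document}
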